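\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Res}{Res}
\newcommand{\e}{\epsilon}
\newcommand{\lb}{\lambda}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumptions}[theorem]{Assumptions}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Painlev\'e II asymptotics at the leading edge of the KdV oscillatory zone for arbitrary smooth initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the small dispersion limit of the Korteweg-de Vries equation near the leading edge of the oscillatory zone. A Painlev\'e II expansion was known there for analytic initial data with one negative hump, shortly after a generic gradient catastrophe. We prove it, to all orders, for arbitrary smooth decaying data and almost every time after the catastrophe. Exceptional times do occur: at degenerate edge points we obtain the higher members of the Painlev\'e II hierarchy. The proof uses no scattering data, and applies also to periodic and step-like solutions.
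\end{abstract}

\section{Introduction and statement of results}

When weak dispersion is added to a hyperbolic equation, shocks are replaced by zones of rapid oscillations. The way in which these oscillations set in is believed to be independent of the initial data. The basic example is the Korteweg-de Vries (KdV) equation
\begin{equation}\label{KdV}
u_t+6uu_x+\e^2u_{xxx}=0,\qquad u(x,0,\e)=u_0(x),\qquad \e\to0 .
\end{equation}
For $\e=0$ this is the Hopf equation. Its solution $u_H$ is given by $u_H(y+6tu_0(y),t)=u_0(y)$, and has a gradient catastrophe at time $t_c=1/\max(-6u_0')$. Before $t_c$, it approximates the KdV solution for general Sobolev data \cite{MR}. After $t_c$ an oscillatory zone opens. This zone was described, through inverse scattering, by Lax and Levermore \cite{LL}, Venakides \cite{V}, and Deift, Venakides, and Zhou \cite{DVZ}; see \cite{G} for a survey.

\medskip

The left boundary of the zone is called the leading edge. Grava and Klein \cite{GK} found by multiple scales and numerics that the envelope of the oscillations there is the Hastings-McLeod solution \cite{HM} of the Painlev\'e II equation,
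\begin{equation}\label{PII}
q''=sq+2q^3,\qquad q(s)\sim\Ai(s)\quad\mbox{as }s\to+\infty .
\end{equation}
Claeys and Grava \cite[Theorem 1.2]{CG} proved this with an error $O(\e)$. To our knowledge theirs is still the strongest result on the leading edge. It requires that $u_0$ be analytic and decaying in a domain containing two sectors, that it be negative with a single nondegenerate minimum, that the catastrophe be generic, and that $t$ be close to $t_c$. The companion results on the catastrophe \cite{CG1} and on the trailing edge \cite{CG3} concern the same class of data. Most of these restrictions come from the need for precise asymptotics of the reflection coefficient in the complex plane.

\medskip

The purpose of this paper is to remove all of these restrictions at the leading edge.

\subsection{Statement of results}

\begin{assumptions}\label{ass}
The function $u_0$ is real, smooth, and bounded together with all its derivatives. For each $\e>0$, $u(x,t,\e)$ is a real smooth solution of \eqref{KdV} which is bounded with all its derivatives on bounded time intervals. These bounds may depend on $\e$ in any way.
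\end{assumptions}

Such a solution exists, for instance, if $u_0\in H^\infty(\mathbb R)$ or if $u_0$ is smooth and periodic \cite{BS}.

We first locate the edge in terms of $u_0$. Let $y,\lb\in\mathbb R$. If $\lb<u_0(y)$, let $y_\lb$ be the first point to the right of $y$ where $u_0=\lb$. If $\lb>u_0(y)$, let it be the first such point to the left. We put $y_\lb=+\infty$, respectively $-\infty$, if there is none. Define $T(\lb;y)\in(0,\infty]$ by
\begin{equation}\label{T}
T(\lb;y)=\begin{cases}
\displaystyle\frac1{12\sqrt{u_0(y)-\lb}}\int_y^{y_\lb}\frac{dy'}{\sqrt{u_0(y')-\lb}},&\lb<u_0(y),\\[2.5ex]
1/\max(-6u_0'(y),0),&\lb=u_0(y),\\[1ex]
\displaystyle\frac1{4(\lb-u_0(y))^{3/2}}\int_{y_\lb}^y\sqrt{\lb-u_0(y')}\,dy',&\lb>u_0(y).
\end{cases}
\end{equation}
If $\lb<u_0(y)$ and $T(\lb;y)<\infty$, then $y_\lb$ is finite and $u_0'(y_\lb)<0$. The substitution $u_0(y')=\lb+\sigma^2$ near $y_\lb$ shows that $T$ and
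\[
\phi(\lb;y,t)=4t(u_0(y)-\lb)^{3/2}-\int_y^{y_\lb}\sqrt{u_0(y')-\lb}\,dy'
\]
are smooth near such a point $(\lb,y)$, and analytic if $u_0$ is. We have
\begin{equation}\label{dphi}
\phi_\lb=6\sqrt{u_0(y)-\lb}\,(T-t),\quad \phi_y=(1+6tu_0'(y))\sqrt{u_0(y)-\lb},\quad \phi_t=4(u_0(y)-\lb)^{3/2}.
\end{equation}

\begin{definition}
Let $t>0$, $y^-\in\mathbb R$, $u^-=u_0(y^-)$, and $x^-=y^-+6tu^-$. We call $x^-$ a \emph{Hopf point} at time $t$ if $T(\lb;y^-)>t$ for all real $\lb$. We call it a \emph{leading edge point} if $\min_\lb T(\lb;y^-)=t$ and all minimizers lie below $u^-$. The minimizers are its \emph{levels}. A level has \emph{order} $n$ if $T(\cdot\,;y^-)-t$ vanishes there to order exactly $2n$. A leading edge point is \emph{regular} if it has a single level, of order $1$.
\end{definition}

In both cases $1+6tu_0'(y^-)>0$. For $x$ near $x^-$ there is thus a unique $y_0=y_0(x)$ near $y^-$ with $x=y_0+6tu_0(y_0)$, and we put $u_H(x,t)=u_0(y_0)$. With a level $v$ of order $n$ we associate
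\begin{equation}\label{param}
\begin{aligned}
&D=u^--v,&&c=\frac{12\sqrt D}{(2n)!}\,\partial_\lb^{2n}T(v;y^-)>0,\\
&s=-\frac{x-x^-}{\sqrt D\,(c\,\e^{2n})^{1/(2n+1)}},\qquad&&\Theta=2\phi(v;y_0(x),t).
\end{aligned}
\end{equation}

\begin{theorem}\label{thm1}
Let Assumptions \ref{ass} hold, and let $x^-$ be a regular leading edge point at any time $t>0$. There is $\delta>0$ such that for every $L>0$, uniformly for $-\delta\le x-x^-\le L\e^{2/3}$,
\begin{multline}\label{main}
u(x,t,\e)=u_H(x,t)-4\Big(\frac\e c\Big)^{1/3}q(s)\cos\frac\Theta\e\\
+4\Big(\frac\e c\Big)^{2/3}\Big[H(s)\sin\frac\Theta\e-\frac{q(s)^2}D\sin^2\frac\Theta\e\Big]+O(\e).
\end{multline}
Here $q$ is the solution \eqref{PII} and, with $p=q'^2-sq^2-q^4$ and $c_2=(\partial_\lb^3T/\partial_\lb^2T)(v;y^-)$,
\[
H=\frac{c_2}6(q'+pq)-\frac{q'+5pq}{4D}+\Big(\frac{c_2}{12}-\frac3{8D}\Big)s^2q .
\]
For $|x-x^-|\le L\e^{2/3}$, the expansion of $u-u_H$ continues to all orders in $\e^{1/3}$. Its coefficients are polynomials in $s$, $q(s)$, $q'(s)$, and $e^{\pm i\Theta/\e}$.
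\end{theorem}

The next result shows that regularity imposes no condition on $u_0$.

\begin{theorem}\label{thm2}
Let $u_0$ be as in Assumptions \ref{ass}.
\begin{itemize}
\item[(i)] For almost every $t>0$, all leading edge points at time $t$ are regular.
\item[(ii)] Suppose that $u_0'$ tends to $0$ at $\pm\infty$ and takes a negative value. For all $t>t_c$ outside a set $\mathcal N$ of measure zero, there is a regular leading edge point $x^-(t)$ such that every $x<x^-(t)$ is a Hopf point.
\item[(iii)] If moreover $u_0$ is real analytic, $\mathcal N$ can be taken finite in every bounded interval.
\item[(iv)] For every $n$ there are a negative Schwartz function $u_0$ with a single hump, a time $t$, and a leading edge point $x^-$ with a single level, of order $n$, such that every $x<x^-$ is a Hopf point.
\end{itemize}
\end{theorem}

In particular, \eqref{main} holds at the left edge of the oscillatory zone for \emph{every} nonzero real Schwartz function $u_0$ and almost every $t>t_c$.

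Degenerate edges involve the functions $q_n$ defined in \eqref{Phi1} below, with $q_1=q$. By \cite[Theorem 1.1 and Section 2]{CCG}, $q_n$ is real and smooth on $\mathbb R$, the function $q_n((-1)^{n+1}s)$ solves the homogeneous equation of order $2n$ in the Painlev\'e II hierarchy, and $q_n(s)^{2n}\sim n!^2|s|/(2n)!$ as $s\to-\infty$.

\begin{theorem}\label{thm3}
Let Assumptions \ref{ass} hold.
\begin{itemize}
\item[(i)] Uniformly for $x$ near a Hopf point, $u(x,t,\e)$ has a complete asymptotic expansion in powers of $\e^2$, with leading term $u_H(x,t)$.
\item[(ii)] Let $x^-$ be a leading edge point with levels $v_1,\dots,v_m$ of finite orders $n_1,\dots,n_m$, and let $n=\max n_j$. There is $\delta>0$ such that for every $L>0$, uniformly for
\begin{equation}\label{range}
-\delta\le x-x^-\le L\e^{2n/(2n+1)},
\end{equation}
we have, with $c_j,s_j,\Theta_j$ given by \eqref{param} for the level $v_j$,
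\[
u(x,t,\e)=u_H(x,t)-4\sum_{j=1}^m\Big(\frac\e{c_j}\Big)^{\frac1{2n_j+1}}q_{n_j}(s_j)\cos\frac{\Theta_j}\e+O\big(\e^{\frac2{2n+1}}\big).
\]
\end{itemize}
\end{theorem}

\begin{remark}
If $\lb<u_0(y)$ and $u_0'<0$ on $[y,y_\lb]$, let $f$ be the inverse of $u_0$ there. Then
\begin{equation}\label{Abel}
6T(\lb;y)=-\int_0^1f'\big(\lb+(u_0(y)-\lb)\sigma^2\big)\,d\sigma ,
\end{equation}
so $-6T$ is the function $\theta$ of \cite{CG}. The inequalities of \cite[Section 3.2]{CG} show that the edge considered there is regular. Expanding $u_H$ to first order and $\Theta$ to second order in $x-x^-$ turns \eqref{main} into the formula of \cite[Theorem 1.2]{CG}. The explicit coefficients in \eqref{main} are thus due to Claeys and Grava. For $u_0=-\mathrm{sech}^2$, the function $-f'(\xi)=1/(2|\xi|\sqrt{1+\xi})$ has positive second derivative. Hence $\partial_\lb^2T>0$, and the proof of Theorem \ref{thm2} gives \eqref{main} for every $t>t_c$.
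\end{remark}

\begin{remark}
The words ``almost every'' cannot be dropped. In the examples of Theorem \ref{thm2}(iv) the amplitude is of order $\e^{1/(2n+1)}$, so \eqref{main} fails for $n\ge2$. It was suggested in \cite[Remark 1.6]{CG} that the hierarchy should appear for special data with a non-generic catastrophe. The hierarchy does appear. However, by Theorem \ref{thm2}(iii), for analytic data the edge is governed by \eqref{PII} throughout some interval of times following $t_c$, whether the catastrophe is generic or not.
\end{remark}

\begin{remark}
We do not treat levels of infinite order, or the interior of the oscillatory zone beyond the range \eqref{range}.
\end{remark}

Our proof replaces the scattering transform by the transfer matrix of the Lax pair from $(x,t)$ to a point $(y,0)$. This matrix is entire in the spectral parameter $\lb$ for any initial data; it is introduced in Section \ref{sec2}. In Section \ref{sec3} we let $y$ depend on $\lb$ in such a way that no exponentially large terms arise, and we construct approximations to the transfer matrix which involve only $u_0$. In Section \ref{sec4} a Liouville-type argument shows that these approximations determine $u(x,t,\e)$, and Theorems \ref{thm1} and \ref{thm3} follow. Theorem \ref{thm2} is proved in Section \ref{sec5}.

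Several ingredients are borrowed. The Painlev\'e parametrix with a $\lb$-dependent parameter $s$ follows \cite{CK,CG}. Absorbing a small lack of analyticity in a $\bar\partial$ estimate is in the spirit of \cite{MM}. Our choice of $y$ is a complex version of the physical picture in which the edge moves with the linear group velocity, see \cite{K}. Theorem \ref{thm2} parallels the generic regularity of equilibrium measures \cite{KM}.

\section{Transfer matrices for KdV and their WKB asymptotics}\label{sec2}

\subsection{Construction of the transfer matrix}

We write $\tau$ for the running time, and $\sigma_1,\sigma_2,\sigma_3$ for the Pauli matrices. For a real smooth function $w(x,\tau)$, put $b=-4\lb-2w$, $\mathcal K=w_\tau+6ww_x+\e^2w_{xxx}$, and
\[
A=\mat01{\lb-w}0,\qquad B=\mat{\e w_x}b{\e^2w_{xx}+b(\lb-w)}{-\e w_x}.
\]
Then
\begin{equation}\label{curv}
A_\tau-B_x+\e^{-1}[A,B]=-\mathcal K\mat0010 .
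\end{equation}
For a path $\gamma$ in the $(x,\tau)$-plane, let $M_\gamma[w]$ be the final value of the solution of $\e\,d\Psi=(A\,dx+B\,d\tau)\Psi$ along $\gamma$ with initial value $I$. It is entire in $\lb$ and has determinant $1$. For the KdV solution it depends only on the endpoints of $\gamma$. We write $M(y,\lb)$ for the transfer matrix of the KdV solution from the point $(x,t)$ under study to $(y,0)$. Its dependence on $y$ involves only the initial data:
\begin{equation}\label{My}
\e M_y=A_0M,\qquad A_0=\mat01{\lb-u_0(y)}0 .
\end{equation}

\subsection{WKB asymptotics}

Fix a large integer $N$, and put $h(\lb)=\e/(1+|\lb|)$. We call a quantity \emph{moderate} if it is $O(h^{-C})$, and \emph{negligible} if it is $O(h^{aN-C})$, where the exponents $a,C>0$ do not depend on $N$. The implied constants may depend on $N$. Negligible quantities are denoted by $\mathsf n$, and $P\approx Q$ means $P=Q(I+\mathsf n)$. Elsewhere too, $a$ and $C$ denote positive constants which may change from line to line.

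Let $\kappa=\sqrt{\lb-w}$, and consider the two expressions
\[
e_1=\chi^2+\e^2\chi^{1/2}(\chi^{-1/2})_{xx}-\kappa^2,\qquad e_2=\chi_\tau-(b\chi)_x .
\]
By induction, $e_1=0$ has a unique formal solution $\chi=\sum\e^{2l}\chi_l$ with $\chi_0=\kappa$, and
\begin{equation}\label{chi}
\chi_l=\sum_{k=l+1}^{3l}p_{lk}\,\kappa^{1-2k},\qquad l\ge1,
\end{equation}
where the $p_{lk}$ are real polynomials in $w_x,w_{xx},\dots$. This series satisfies $e_2=0$ when $w_\tau$ is replaced by $-6ww_x-\e^2w_{xxx}$. These are the classical conservation laws of KdV. Indeed, $g=1/\chi$ satisfies $\kappa^2g^2-\e^2(\frac12gg_{xx}-\frac14g_x^2)=1$, and applying $\partial_\tau-b\partial_x$ gives
\[
2\kappa^2gf-\tfrac12\e^2(fg_{xx}+gf_{xx}-g_xf_x)=g^2\mathcal K,\qquad f=-g^2e_2 .
\]
Thus $\mathcal K=0$ implies $f=0$, order by order.

From now on $\chi$ denotes the sum over $l\le N$. We use it in two regimes.
\begin{itemize}
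\item[(R1)] $\e\to0$, $w$ and its derivatives are bounded uniformly in $\e$, and $|\lb-w|\ge a\e^{1/4}$.
\item[(R2)] $\e$ is fixed, $w$ is the KdV solution, and $\lb\to\infty$. Here the implied constants may depend on $\e$.
\end{itemize}
By \eqref{chi}, each order in the series gains a factor $\e^2(|\kappa|^{-2}+|\kappa|^{-6})$. Hence $e_1$ is negligible in both regimes. Denoting the linearization with respect to $w$ by $d_w$, we also have $e_2=d_w\chi[\mathcal K]-\e^{2N+2}d_w\chi_N[w_{xxx}]$. So $e_2$ and $\partial_xe_2$ are negligible in (R2). They are negligible in (R1) if $\lb$ is bounded and $\mathcal K$ is $O(\e^{2N+2})$ with all its derivatives.

Put $\beta=-\e\chi_x/(2\chi)$ and
\[
W=\chi^{-1/2}\mat11{\beta+\chi}{\beta-\chi},\qquad \alpha=\chi\,(dx+b\,d\tau).
\]
For a path $\gamma$ from $\gamma_0$ to $\gamma_1$, define
\begin{equation}\label{Wgamma}
W_\gamma[w]=W(\gamma_1)\exp\Big(\frac{\sigma_3}\e\int_\gamma\alpha\Big)W(\gamma_0)^{-1},
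\end{equation}
where the roots are continued along $\gamma$. This matrix has determinant $1$ and does not depend on the initial choice of the roots. It is therefore analytic in $\lb$ wherever (R1) or (R2) holds along $\gamma$, also across the real axis. Estimates for such matrices will be proved for non-real $\lb$, and extend by continuity.

\begin{proposition}\label{WKB}
In either regime, let $\gamma$ be a path of moderate length on which $e_1,e_2,\partial_xe_2$ are negligible, and suppose that $\Re\int\alpha=O(\e)$ over all subarcs of $\gamma$. Then $M_\gamma[w]\approx W_\gamma[w]$. Moreover $W_\gamma[w]\approx W_{\gamma'}[w]$ if $\gamma$ can be deformed to $\gamma'$, with fixed endpoints, across a moderate area on which the regime holds and $e_2$ is negligible.
\end{proposition}

\begin{proof}
Direct substitution gives
\begin{equation}\label{Wx}
\e W_x+\chi W\sigma_3=\Big(A+e_1\mat0010\Big)W .
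\end{equation}
It also shows that $\e W_\tau+b\chi W\sigma_3-BW$ is a linear combination of $e_1,e_2,\partial_xe_2$ with moderate coefficients. Write the solution along $\gamma$ as $W\exp(\e^{-1}\sigma_3\int\alpha)Z$. The exponential and its inverse are bounded, so $dZ=\mathsf n\,Z$, and Gronwall's inequality gives the first claim. The second follows from Stokes' theorem, since $d\alpha=e_2\,d\tau\wedge dx$.
\end{proof}

\section{Asymptotic analysis near the leading edge}\label{sec3}

We treat the two parts of Theorem \ref{thm3} together. In part (ii), $x$ lies in the range \eqref{range}. In part (i) there are no levels, $|x-x^-|\le\delta$, and we set $n=1$. All estimates are uniform in $x$. We abbreviate $u=u_0(y_0)$, and we write $y_j=y_{v_j}$ for the turning point of the level $v_j$.

Since $1+6\tau u_0'(y^-)>0$ for $0\le\tau\le t$, the Hopf solution $u_H$ is smooth in a fixed tube of characteristics around the one issuing from $y^-$. Solving linear transport equations in this tube, we find
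\[
w_N=u_H+\e^2u^{(1)}+\dots+\e^{2N}u^{(N)},\qquad u^{(l)}|_{\tau=0}=0,
\]
for which $\mathcal K$ is $O(\e^{2N+2})$ with all its derivatives. On the rest of the line $\tau=0$ we put $w_N=u_0$. In this section $\chi,\alpha,W$ refer to $w=w_N$, and $W_*$ is the value of $W$ at $(x,t)$.

Put $r=\e^{1/(24n+8)}$, so that $r^{6n+2}=\e^{1/4}$. We will use local parametrices in the shrinking disks
\[
\mathcal U=\{|\lb-u|\le\e^{1/4}\},\qquad \mathcal V_j=\{|\lb-v_j|\le r\}.
\]
If $x^--x>r^{1/2}$, the disks $\mathcal V_j$ are omitted.

\subsection{Choice of the base point}

Let $\Gamma_y$ be the path which follows the characteristic from $(x,t)$ down to $(y_0,0)$, and then the line $\tau=0$ to $(y,0)$. The leading term of $\int_{\Gamma_y}\alpha$ is
\[
S(y,\lb)=4t(\lb-u)^{3/2}+\int_{y_0}^y\sqrt{\lb-u_0(y')}\,dy',
\]
where we take principal branches. For $z\notin\mathbb R$, $\partial_y\Re S(y,z)$ has a positive lower bound in $y$. So there is a unique real $Y(z)$ with
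\[
\Re S(Y(z),z)=0 .
\]
The conditions on $T$ ensure that $\Gamma_{Y(z)}$ avoids turning points, unless $z$ is close to $u$ or to a level.

\begin{proposition}\label{Y}
If $\delta$ is small, the following holds for small $\e$ and all $z\notin\mathbb R$.
\begin{itemize}
\item[(a)] $|Y(z)-y_0|\le C(1+|z|)$.
\item[(b)] Suppose that $|z-u|\ge\e^{1/4}/2$ and, unless the $\mathcal V_j$ are omitted, that $|z-v_j|\ge r/2$ for all $j$. Then $|z-u_0(y)|\ge a\e^{1/4}$ for all $y$ between $y_0$ and $Y(z)$.
\item[(c)] If $z\in\mathcal V_j$, then $|Y(z)-y_j|\le r^{1/2}$. If in addition $|z-v_j|\ge r/2$ and $|\Im z|<\e^{1/4}$, then $u_0(Y(z))-\Re z\ge r^{4n+1}$.
\end{itemize}
\end{proposition}

\begin{proof}
With $\mu=z-u$, the equation for $Y$ reads
\begin{equation}\label{Yeq}
\int_{y_0}^{Y}\omega(y,z)\,dy=4t(|\mu|-2\Re\mu),\qquad
\omega=\frac{\Re\sqrt{z-u_0(y)}}{\Re\sqrt\mu}=\frac{\Im\sqrt\mu}{\Im\sqrt{z-u_0(y)}}>0 .
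\end{equation}
The two expressions for $\omega$ show that $\omega\to1$ uniformly as $z\to\infty$. Thus (a) and (b) hold for large $z$. They are clear on compact subsets of $\mathbb C\setminus\mathbb R$. It remains to consider a neighborhood of each real point $\lb_0$. For real $\lb\ne u$, the function $\omega$ extends continuously to $z=\lb$ and $y$ between $y_0$ and $y_\lb$, $y\neq y_\lb$. By \eqref{T},
\begin{equation}\label{Teq}
\int_{y_0}^{y_\lb}\omega(y,\lb)\,dy=4T(\lb;y_0)\big(|\lb-u|-2(\lb-u)\big).
\end{equation}

\emph{Case 1: $\lb_0\ne u^-,v_1,\dots,v_m$.} Here $T(\lb_0;y^-)>t$. By \eqref{Teq}, for $y_0=y^-$ and $z=\lb_0$, the integral of $\omega$ passes the value required in \eqref{Yeq} on a compact interval where $u_0\neq\lb_0$. This remains true for nearby $y_0$ and $z$. So $Y(z)$ lies in that interval, and (a) and (b) follow.

\emph{Case 2: $\lb_0=u^-$.} For small $\mu$, let $\gamma_z$ be the path $(X(\tau),\tau)$, run from $\tau=t$ to $\tau=0$, where
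\begin{equation}\label{ray}
\dot X=6u_H+4(2\Re\nu-|\nu|),\qquad \nu=z-u_H(X,\tau),\qquad X(t)=x .
\end{equation}
By the Hopf equation, $\dot\nu=-(\dot X-6u_H)\partial_xu_H=O(|\nu|)$. Hence $|\nu|\asymp|\mu|$ and $X-y_0-6u\tau=O(|\mu|)$, and in particular $\gamma_z$ stays in the tube. On the horizontal segment from the characteristic to $(X(\tau),\tau)$, the function $z-u_H$ is within $O(|\mu|^2)$ of the segment $[\mu,\nu(\tau)]$. Since $\Im\nu$ is constant, the latter segment lies in the range of $\nu$. Therefore
\begin{equation}\label{between}
|z-u_H|\asymp|\mu|\qquad\mbox{between the characteristic and }\gamma_z .
\end{equation}
Since $\Re\nu^{3/2}=(2\Re\nu-|\nu|)\Re\nu^{1/2}$, equation \eqref{ray} says that
\begin{equation}\label{neutral}
\Re\big[\nu^{1/2}(\dot X-4z-2u_H)\big]=0 .
\end{equation}
The form $\sqrt{z-u_H}\,(dx-(4z+2u_H)d\tau)$ is closed, so $X(0)=Y(z)$. Now (a) and (b) follow from \eqref{between}.

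\emph{Case 3: $\lb_0=v_j$.} Let $\varrho=\max(|z-v_j|,r)$, which is small. For $y-y_j\in[\frac12\varrho^{1/2},\varrho^{1/2}]$ we have $\omega\ge a\varrho^{-3/4}$. The integral of $\omega$ over this interval is large, so $y_0<Y(z)\le y_j+\varrho^{1/2}$. This proves (a) and the upper bound for $Y$ in (c).

If $|\Im z|\ge\varrho^{6n+2}$, then (b) is trivial. Otherwise put $\lb=\Re z$. By \eqref{dphi}, $\partial_yT<0$ near $(v_j,y^-)$. Under the hypothesis of (b) this gives
\[
T(\lb;y_0)-t\ge a|\lb-v_j|^{2n}+a\max(x^--x,0)-C\e^{2/3}\ge a'\varrho^{2n}.
\]
Let $y'$ be the point just left of $y_\lb$ where $u_0-\lb=\varrho^{4n+1}$. Stopping the integral \eqref{Teq} at $y'$ lowers it by $O(\varrho^{2n+1/2})$. Replacing then $\lb$ by $z$ changes $\omega$ by a factor $1+O(\varrho^{2n+1})$. The integral up to $y'$ therefore still exceeds the right side of \eqref{Yeq}, and $Y(z)<y'$. This proves (b) and the last claim in (c).

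Finally let $z\in\mathcal V_j$, so that $|x-x^-|\le r^{1/2}$ and $T(v_j;y_0)=t+O(r^{1/2})$. Stopping the integral \eqref{Teq} for $\lb=v_j$ at $y_j-r^{1/2}$ lowers it by at least $ar^{1/4}$. Replacing then $v_j$ by $z$ changes it by $O(r^{1/2})$. Hence $Y(z)>y_j-r^{1/2}$.
\end{proof}

For $z\notin\mathbb R$ let $\mathcal D_z=\{|\lb-z|<h(z)^2\}$. These disks cover $\mathbb C$. The function $\Re\sqrt{\,\cdot\,}$ is H\"older continuous of exponent $1/2$ on $\mathbb C$, so (a) gives $\Re S(Y(z),\lb)=O(\e)$ on $\mathcal D_z$. Since $\Re S$ is monotone in $y$,
\begin{equation}\label{ReS}
\Re S(y,\lb)=O(\e)\qquad\mbox{for }\lb\in\mathcal D_z\cap\mathcal D_{z'}\mbox{ and $y$ between $Y(z)$ and $Y(z')$}.
\end{equation}

\subsection{Outside parametrix}

Define
\[
P^{(\infty)}(y,\lb)=W_{\Gamma_y}[w_N].
\]
Let $z,z'$ satisfy the hypothesis of Proposition \ref{Y}(b), and let $y,\lb$ be as in \eqref{ReS}. Then (R1) holds on $\Gamma_y$. On the characteristic $\alpha=\chi(6u+b)\,d\tau$, and
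\begin{equation}\label{dw}
\partial_w\big[\kappa\,(6u+b)\big]=3(w-u)/\kappa .
\end{equation}
Together with \eqref{chi} and Proposition \ref{Y}(a), this gives $\int_{\Gamma_y}\alpha=S+O(\e)$, uniformly in $\lb$. So $P^{(\infty)}$ is moderate by \eqref{ReS}. By \eqref{Wx} it solves $\e P_y=(A_0+\mathsf n)P$. Using \eqref{My} we get $(M^{-1}P)_y=(M^{-1}P)\,\mathsf n$, and hence
\begin{equation}\label{move}
(M^{-1}P)(Y(z'),\lb)\approx(M^{-1}P)(Y(z),\lb)\qquad\mbox{on }\mathcal D_z\cap\mathcal D_{z'}
\end{equation}
for $P=P^{(\infty)}$.

\subsection{Local parametrix near $u$}

We allow $u_0'(y^-)$ to vanish, so Airy functions are not available near $u$. Instead, for $z\in\mathcal U\setminus\mathbb R$ we use the transfer matrix of $w_N$ along the path \eqref{ray},
\[
P_z(\lb)=M_{\gamma_z}[w_N].
\]

\begin{proposition}\label{Pu}
Let $z,z'\in\mathcal U\setminus\mathbb R$ and $\lb\in\mathcal D_z\cap\mathcal D_{z'}$. Then
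\[
M(Y(z'),\lb)^{-1}P_{z'}(\lb)\approx M(Y(z),\lb)^{-1}P_z(\lb).
\]
If $|z-u|\ge\e^{1/4}/2$, then $P_z(\lb)\approx P^{(\infty)}(Y(z),\lb)$ on $\mathcal D_z$.
\end{proposition}

\begin{proof}
Along $\gamma_z$ the equation is $\dot\Psi=G_z\Psi$. Since $\lb-z$ and $w_N-u_H$ are $O(\e^2)$,
\[
G_z=\frac{\dot X-4z-2u_H}\e\mat01\nu0+(\partial_xu_H)\sigma_3+O(\e),\qquad \dot X-4z-2u_H=O(|z-u|).
\]
If $|z-u|\le\e$, then $G_z$ is bounded. Otherwise we make the gauge transformation with the matrix $\left(\begin{smallmatrix}1&1\\\sqrt\nu&-\sqrt\nu\end{smallmatrix}\right)$. By \eqref{neutral} and $\dot\nu/\nu=O(1)$, the new generator is an imaginary diagonal matrix plus a bounded one. In both cases the transfer matrices over all subarcs of $\gamma_z$ are moderate.

Equation \eqref{ray} is Lipschitz in $X$ and $z$, so $\gamma_z$ and $\gamma_{z'}$ are $O(\e^2)$ apart. Let $Z(\tau)$ be the horizontal transfer matrix of $w_N$ from $\gamma_{z'}$ to $\gamma_z$ at time $\tau$. Then $Z(t)=I$, and \eqref{curv} gives $\dot Z=G_zZ-ZG_{z'}+\mathsf n$. Duhamel's formula yields $Z(0)P_{z'}=P_z+\mathsf n$. Since $Z(0)=M(Y(z),\lb)M(Y(z'),\lb)^{-1}$, this is the first claim.

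If $|z-u|\ge\e^{1/4}/2$, then (R1) holds between $\gamma_z$ and $\Gamma_{Y(z)}$ by \eqref{between}. By \eqref{neutral} and \eqref{chi}, $\Re\alpha=O(\e)\,d\tau$ on $\gamma_z$. The second claim now follows from Proposition \ref{WKB}.
\end{proof}

\subsection{Local parametrix near a level}

\subsubsection{Model RH problem related to the Painlev\'e II hierarchy}

For an integer $n\ge1$, put
\[
\theta(\zeta;s)=\frac{(2\zeta)^{2n+1}}{4n+2}+s\zeta,\qquad\vartheta=\frac\pi{4n+2}.
\]
Let $\Sigma_1$ consist of the rays $\arg\zeta=\vartheta$ and $\arg\zeta=\pi-\vartheta$, and let $\Sigma_2$ be its complex conjugate. Both are oriented from left to right. They divide the plane into a top sector, a bottom sector, and two side sectors. We use the following Riemann-Hilbert (RH) problem.

\subsubsection*{RH problem for $\Phi$}
\begin{itemize}
\item[(a)] $\Phi(\zeta;s)$ is analytic and bounded for $\zeta\in\mathbb C\setminus(\Sigma_1\cup\Sigma_2)$.
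\item[(b)] $\Phi_+=\Phi_-\mat1{ie^{2i\theta}}01$ on $\Sigma_1$, and $\Phi_+=\Phi_-\mat10{ie^{-2i\theta}}1$ on $\Sigma_2$.
\item[(c)] $\Phi\sim I+\sum_{l\ge1}\Phi_l(s)\zeta^{-l}$ as $\zeta\to\infty$.
\end{itemize}

This problem is uniquely solvable for every real $s$. Indeed $\Phi=\sigma_1e^{-\pi i\sigma_3/4}\Psi e^{i\theta\sigma_3}e^{\pi i\sigma_3/4}\sigma_1$, where $\Psi$ is the solution constructed in \cite[Section 2]{CCG}, with thinning parameter $1$ and all deformation parameters $0$. The symmetry $\Phi(-\zeta)=\sigma_2\Phi(\zeta)\sigma_2$ allows us to define $p_n$ and $q_n$ by
\begin{equation}\label{Phi1}
\Phi_1=\tfrac i2p_n\sigma_3-\tfrac12q_n\sigma_1 .
\end{equation}
For $n=1$, see \cite{FIKN} and \cite[Section 3.6]{CG}, we have $q_1=q$, $p_1=p$, $p'=-q^2$, and
\begin{equation}\label{logPhi}
\log\Phi=\frac{\Phi_1}\zeta-\frac{q'+pq}{4\zeta^2}\,\sigma_2+O(\zeta^{-3}).
\end{equation}
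In this case the Lax pair determines every $\Phi_l$ as a polynomial in $s,q,q'$.

For every $L'$ there is $\delta'>0$ such that $\Phi$ is analytic in $s$, and (a) and (c) hold uniformly, in the set
\begin{equation}\label{sdomain}
\Re s\ge-L',\qquad|\Im s|\le\delta'(1+|\Re s|).
\end{equation}
Moreover the $\Phi_l$ and their derivatives are $O(e^{-a|s|})$ there. For bounded $s$ this follows by perturbation from real $s$. For large $s$ with $|\arg s|\le\vartheta/2$, move the jumps to $\Sigma_1+i$ and $\Sigma_2-i$. This multiplies $\Phi$ by factors $I+O(e^{-a|\zeta|^{2n+1}})$. The new jumps are $I+O(e^{-a|s|-a|\zeta|^{2n+1}})$, and small norm theory applies.

\subsubsection{Airy solutions at the turning point}

Fix a level $v=v_j$. We work in the region
\begin{equation}\label{region}
y\in\mathbb R,\qquad|y-y_j|\le r^{1/2},\qquad|\lb-v|\le2r ,
\end{equation}
and take $\arg(\lb-w)\in(0,2\pi)$ in all roots. In the lower half plane this changes the sign of $S$, which does not affect \eqref{ReS}. With this choice, $W_*$ is analytic in a fixed neighborhood of $v$.

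Let $U$ be a Taylor polynomial of $u_0$ at $y_j$. We take its degree so high that $u_0-U$, and those of its derivatives which occur below, are $O(\e^N)$ in \eqref{region}. Following Cherry \cite{C}, we construct $\xi=\sum_{l\le N}\e^{2l}\xi_l(y,\lb)$, real analytic near $(y_j,v)$, such that
\begin{equation}\label{Cherry}
\xi\xi_y^2+\e^2\xi_y^{1/2}(\xi_y^{-1/2})_{yy}=\lb-U(y)+O(\e^{2N+2}).
\end{equation}
Here $\frac23\xi_0^{3/2}$ is the integral of $\sqrt{\lb-U}$ from the simple zero of $\lb-U$ near $y_j$ to $y$. In the coordinate $\xi_0$, each further equation has the form $(2\xi_0\partial_{\xi_0}+1)\xi_l=$ (a known analytic function), and is solved by a power series. Both $\xi_y$ and $\xi_\lb$ are positive at $(y_j,v)$. In particular $\Im\xi/\Im\lb\asymp1$ in \eqref{region}. We take $\arg\xi\in(0,2\pi)$.

Given a polynomial $\varphi(\lb)$, define for $l=0,1,2,3$
\[
\psi_l=2\sqrt\pi\,e^{-\pi il/6}\,\e^{-1/6}\,\xi_y^{-1/2}\Ai\big(e^{-2\pi il/3}\e^{-2/3}\xi\big)\,e^{(-1)^li\varphi/\e}.
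\]
By \eqref{Cherry}, these functions solve one and the same equation $\e^2\psi_{yy}=(\lb-u_0+\mathsf n)\psi$ in \eqref{region}. The connection formula for $\Ai$ gives
\begin{equation}\label{conn}
\psi_0=\psi_2+ie^{2i\varphi/\e}\psi_1,\qquad\psi_1=\psi_3+ie^{-2i\varphi/\e}\psi_2 .
\end{equation}
We write $\vec\psi_l=(\psi_l,\e\partial_y\psi_l)^T$.

\begin{proposition}\label{Airy}
There is a real polynomial $\varphi(\lb)=\varphi(\lb;x,\e)$, depending smoothly on $(x,\e^2)$, which for $\e=0$ is the Taylor polynomial of degree $N$ of $\phi(\cdot\,;y_0,t)$ at $v$, such that the following holds for non-real $\lb$ in \eqref{region}.
\begin{itemize}
\item[(i)] $S=\frac23\xi^{3/2}-i\varphi+O(\e^2)$.
\item[(ii)] Suppose that (R1) holds on $\Gamma_y$ and that $|\arg\xi-2\pi l/3|\le2\pi/3$. Then, up to a negligible relative error, $\vec\psi_l$ is the first column of $P^{(\infty)}W_*$ if $l$ is odd, and the second column if $l$ is even.
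\end{itemize}
\end{proposition}

\begin{proof}
Fix $\hat y<y_j$ such that $u_0'<0$ on $[\hat y,y_j]$. Near this interval, on the line $\tau=0$, we integrate \eqref{chi} by parts repeatedly, using $\kappa_y=-u_0'/(2\kappa)$. This gives
\[
\chi=\partial_y\mathcal O+\hat p\,\kappa^{4N+1},
\]
where $\mathcal O$ is an odd Laurent polynomial in $\kappa$. Its coefficients and $\hat p$ are real polynomials in $\e^2$, $1/u_0'$, and the derivatives of $u_0$. At $\e=0$, $\mathcal O$ contains only positive powers of $\kappa$. Since $\kappa^4=O(r)$ in \eqref{region},
\[
\int_{\Gamma_y}\alpha=\mathcal O(y)+\Big[\int_{\Gamma_{\hat y}}\alpha-\mathcal O(\hat y)+\int_{\hat y}^{y_j}\hat p\,\kappa^{4N+1}dy'\Big]+O(r^N).
\]
The bracket is analytic in $\lb$ in a fixed disk around $v$ slit along $[v,\infty)$. It has $2N$ bounded derivatives there, and it is purely imaginary for $\lb<v$. We define $-i\varphi$ as its Taylor polynomial of degree $N$ at $v$. Then
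\begin{equation}\label{split}
\int_{\Gamma_y}\alpha=\mathcal O(y)-i\varphi(\lb)+O(r^N).
\end{equation}
For $\e=0$, $\lb<v$, and $y=y_\lb$, we have $S=-i\phi$ and $\mathcal O(y)=0$. So the bracket equals $-i\phi+O(|\lb-v|^{2N})$, which identifies $\varphi$ at $\e=0$.

The formal solutions of $\e^2f''=\xi f$ of the form $\xi^{-1/4}e^{\pm\frac23\xi^{3/2}/\e}(1+\sum_{k\ge1}d_k\e^k\xi^{-3k/2})$ are unique. Hence they coincide with the phase-integral solutions $g'(\xi)^{-1/2}e^{\pm g(\xi)/\e}$, where $g=\frac23\xi^{3/2}(1+\sum_{k\ge1}g_k\e^{2k}\xi^{-3k})$. Let $\mathcal A$ be the expansion of $g(\xi(y,\lb))$ in powers of $\e^2$, truncated after $\e^{2N}$. Under the hypotheses of (ii) we have $|\xi|\ge a\e^{1/4}$, and the asymptotic series of $\Ai$ gives
\begin{equation}\label{psiA}
\psi_l=\mathcal A_y^{-1/2}\exp\big((-1)^{l+1}(\mathcal A-i\varphi)/\e\big)(1+\mathsf n).
\end{equation}
This formula may be differentiated in $y$.

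Let $\kappa_U,\chi_U,\mathcal O_U,\hat p_U$ be the above objects for the potential $U$. By \eqref{Cherry} and the uniqueness of the formal solution of $e_1=0$, we have $\mathcal A_y=\chi_U$. Both $\mathcal A$ and $\mathcal O_U$ change sign when $y$ goes once around the complex zero of $\lb-U$. So $\mathcal A-\mathcal O_U$ is the integral of $\hat p_U\kappa_U^{4N+1}$ from this zero, with no additive constant, and it is $O(r^N)$. Under (R1), replacing $U$ by $u_0$ changes $\mathcal O,\chi,\chi_y$ by negligible amounts. Comparing \eqref{psiA} with \eqref{split} and \eqref{Wgamma} proves (ii).

For the terms of order $\e^0$ the comparison needs no lower bound on $\kappa$, because only positive powers occur. It gives $S=\frac23\xi_0^{3/2}-i\varphi|_{\e=0}+\mathsf n$, and (i) follows for large $N$.
\end{proof}

\subsubsection{Construction of the parametrix}

We use the model problem of order $n_j$, and put $\eta=\e^{1/(2n_j+1)}$. In a fixed neighborhood of $v$, define a real conformal map $\zeta(\lb)$ and an analytic function $\hat s(\lb)$ by
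\begin{equation}\label{zeta}
\varphi(\lb;x^-,0)-\varphi(v;x^-,0)=\frac{(2\zeta)^{2n_j+1}}{4n_j+2},\qquad
\frac{\varphi(\lb)-\varphi(v)}\e=\theta\Big(\frac{\zeta(\lb)}\eta;\hat s(\lb)\Big).
\end{equation}
By \eqref{dphi}, $2\zeta'(v)=c_j^{1/(2n_j+1)}$ and $\partial_x\phi(\lb;y_0(x),t)=\sqrt{u-\lb}$. Hence
\begin{equation}\label{shat}
\hat s(\lb)=\frac{x-x^-}{\eta^{2n_j}}\Big[\frac{\sqrt{u^--\lb}-\sqrt{u^--v}}{\zeta(\lb)}+O\big(|x-x^-|+|\lb-v|^N\big)\Big]+O(\e).
\end{equation}
In particular $\hat s(\lb)=s_j(1+O(|\lb-v|+|x-x^-|))+O(\e)$. Now $s_j$ is bounded below by \eqref{range}, and $|x-x^-|\le r^{1/2}$. So $\hat s(\lb)$ lies in a set \eqref{sdomain} for $\lb$ in a small fixed disk around $v$. Put $\Omega=2\varphi(v)/\e$ and
\[
\Phi^{(j)}(\lb)=e^{i\Omega\sigma_3/2}\,\Phi\big(\zeta(\lb)/\eta;\hat s(\lb)\big)\,e^{-i\Omega\sigma_3/2}.
\]

Let $F$ be the matrix $(\vec\psi_1,\vec\psi_0)$ if $\zeta(\lb)$ is in the top sector, $(\vec\psi_1,\vec\psi_2)$ in the side sectors, and $(\vec\psi_3,\vec\psi_2)$ in the bottom sector. Its determinant is $-2$. By \eqref{conn} and \eqref{zeta}, $F$ and $\Phi^{(j)}$ have the same jumps. Therefore
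\[
P^{(j)}(y,\lb)=F(y,\lb)\,\Phi^{(j)}(\lb)^{-1}W_*(\lb)^{-1}
\]
is analytic in $\lb$ in \eqref{region}.

\begin{proposition}\label{Pv}
For $z,z'\in\mathcal V_j\setminus\mathbb R$, relation \eqref{move} holds with $P=P^{(j)}$. If moreover $|z-v|\ge r/2$, then $F\approx P^{(\infty)}W_*$ for $y=Y(z)$ and $\lb\in\mathcal D_z$.
\end{proposition}

\begin{proof}
We take $\Im\lb>0$, so that $0<\arg\xi<\pi$. In the lower half plane the argument is the same, with $\psi_l$ replaced by $\psi_{3-l}$. By Proposition \ref{Y}(c), the values of $y$ in \eqref{ReS} lie in \eqref{region}.

In the side sectors we have $\Im\zeta^{2n_j+1}\ge|\zeta|^{2n_j}\Im\zeta$. The real polynomial $\varphi-\varphi(\cdot\,;x^-,0)$ has derivative $-(x-x^-)\big(\frac12(u^--v)^{-1/2}+o(1)\big)+O(\e^2)$. By \eqref{range}, it follows that
\begin{equation}\label{Imphi}
\Im\varphi\ge\big(a|\lb-v|^{2n_j}-C\eta^{2n_j}\big)\Im\lb\ge-C\e\qquad\mbox{in the side sectors.}
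\end{equation}
By \eqref{ReS} and Proposition \ref{Airy}(i),
\begin{equation}\label{balance}
\tfrac23\Re\xi^{3/2}+\Im\varphi=O(\e).
\end{equation}
We have $|\Ai(\sigma)|+|\Ai'(\sigma)|\le C(1+|\sigma|)^{1/4}|e^{-\frac23\sigma^{3/2}}|$ for $|\arg\sigma|\le\pi$. With \eqref{balance}, this shows that $\vec\psi_0$ and $\vec\psi_1$ are moderate. By \eqref{conn} and \eqref{Imphi}, so is $\vec\psi_2$ in the side sectors. Hence $P^{(j)}$ is moderate. It has determinant $1$ and solves $\e P_y=(A_0+\mathsf n)P$, so \eqref{move} follows as before.

Now let $|z-v|\ge r/2$ and $y=Y(z)$. Then (R1) holds on $\Gamma_y$. Proposition \ref{Airy}(ii) applies to $\psi_1$. It also applies to $\psi_0$ if $\arg\xi\le2\pi/3$, and to $\psi_2$ if $\arg\xi\ge2\pi/3$. By \eqref{conn}, it remains to show that $e^{2i\varphi/\e}$ is negligible in the following two cases.

In the top sector with $\arg\xi>2\pi/3$, we have $\Im\xi\ge ar$ and $-\Re\xi^{3/2}\ge(\Im\xi)^{3/2}$. So \eqref{balance} gives $\Im\varphi\ge ar^{3/2}$.

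In a side sector with $\arg\xi<2\pi/3$, we must have $|\Im z|\ge\e^{1/4}$. Otherwise Proposition \ref{Y}(c) would give $\arg\xi=\pi-o(1)$. So \eqref{Imphi} gives $\Im\varphi\ge ar^{2n}\e^{1/4}$.

In both cases $\Im\varphi\ge a\e^{1/2}$, which is enough.
\end{proof}

\subsection{Final transformation $M\mapsto R$}

Let $V_j$ be the matrix obtained from $W_*\Phi^{(j)}W_*^{-1}$ by replacing $\Phi$ with its asymptotic series, truncated after the term of order $N$. It is meromorphic in a fixed disk around $v_j$, with its only pole at $v_j$. For $|\lb-v_j|\ge r/2$ we have $V_j\approx W_*\Phi^{(j)}W_*^{-1}$ and $V_j=I+O(\e^{1/(2n+1)}/|\lb-v_j|)$. Fix a small circle around each $v_j$.

\subsubsection*{RH problem for $E$}
\begin{itemize}
\item[(a)] $E$ is analytic outside the circles, and $E_j$ is analytic inside the $j$-th circle.
\item[(b)] $E=E_jV_j$ on the $j$-th circle.
\item[(c)] $E=I+E^{(1)}/\lb+O(\lb^{-2})$ as $\lb\to\infty$.
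\end{itemize}

This is a small norm problem, so $E$ and $E_j$ exist and are $I+O(\e^{1/(2n+1)})$. Condition (b) continues $E$ analytically to the set where all $|\lb-v_j|\ge r/2$, and $E=I+o(1)$ there. If there are no disks $\mathcal V_j$, we put $E=I$.

For $z\notin\mathbb R$ we define a row vector, analytic on $\mathcal D_z$, by
\begin{equation}\label{R}
R_z(\lb)=(1,0)\,M(Y(z),\lb)^{-1}\times\begin{cases}
P_z(\lb)E(\lb)^{-1},&z\in\mathcal U,\\
P^{(j)}(Y(z),\lb)E_j(\lb)^{-1},&z\in\mathcal V_j,\\
P^{(\infty)}(Y(z),\lb)E(\lb)^{-1},&\mbox{otherwise}.
\end{cases}
\end{equation}
Then, for all non-real $z$ and $z'$,
\begin{equation}\label{glue}
R_{z'}\approx R_z\qquad\mbox{on }\mathcal D_z\cap\mathcal D_{z'}.
\end{equation}
If $z$ and $z'$ belong to the same case of \eqref{R}, this follows from \eqref{move} and Propositions \ref{Pu} and \ref{Pv}. Otherwise one of them, say $z$, lies in $\mathcal U$ or $\mathcal V_j$, within $2\e^2$ of the boundary. The second parts of these propositions then show that $R_z$ is given by the third formula in \eqref{R}, up to $\approx$. For $\mathcal V_j$ the computation is $P^{(j)}E_j^{-1}\approx P^{(\infty)}V_j^{-1}E_j^{-1}=P^{(\infty)}E^{-1}$. Now \eqref{move} applies to $P^{(\infty)}$.

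\section{Asymptotics for $R$ and the KdV solution}\label{sec4}

So far no bound on the KdV solution has been used. It enters only through the behavior of $R_z$ at infinity, for fixed $\e$.

\begin{proposition}\label{infty}
For fixed $\e$ there is a number $d$ such that, as $z\to\infty$ and for $\lb\in\mathcal D_z$,
\[
R_z(\lb)=(1,0)+\frac{R^{(1)}}\lb+O(\lb^{-2}),\qquad
R^{(1)}=\Big(\frac{u(x,t,\e)-w_N(x,t)}4+\frac{d^2}2-E^{(1)}_{11},\ d-E^{(1)}_{12}\Big).
\]
\end{proposition}

\begin{proof}
We work in regime (R2), and mark by a tilde the objects of Section \ref{sec2} built from the KdV solution. Both $\lb^{-1/2}\tilde\chi$ and $\lb^{-3/2}\tilde b\tilde\chi$ are convergent power series in $1/\lb$ with real coefficients, uniformly on $\mathbb R\times[0,t]$, and the first starts with $1$. Since $\Im\lb=2\Re\sqrt\lb\,\Im\sqrt\lb$, it follows for large non-real $\lb$ that
\[
\Re\tilde\chi\asymp\Re\sqrt\lb>0,\qquad|\Re(\tilde b\tilde\chi)|\le C|\lb|\Re\sqrt\lb .
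\]
Let $y=Y(z)$. Let $\gamma$ follow the solution of $\dot X=-\Re(\tilde b\tilde\chi)/\Re\tilde\chi$ from $(x,t)$ down to $\tau=0$, and then run horizontally to $(y,0)$. The length of $\gamma$, and the area between $\gamma$ and $\Gamma_y$, are $O(|\lb|)$. By Stokes' theorem, \eqref{chi}, \eqref{dw}, and \eqref{ReS},
\[
\Re\int_\gamma\tilde\alpha=\Re\int_{\Gamma_y}\tilde\alpha+\mathsf n=\Re S+O(1)=O(1).
\]
The form $\Re\tilde\alpha$ vanishes on the first part of $\gamma$ and has constant sign on the second. The same bound therefore holds on all subarcs. Proposition \ref{WKB} gives $M(y,\lb)\approx\tilde W_{\Gamma_y}$.

The KdV solution and $w_N$ agree at $\tau=0$, so the horizontal part of $\Gamma_y$ cancels in $M^{-1}P^{(\infty)}$:
\[
M^{-1}P^{(\infty)}=\tilde W_*e^{\Delta\sigma_3}W_*^{-1}+\mathsf n,\qquad \Delta=\frac1\e\int_{\Gamma_{y_0}}(\alpha-\tilde\alpha).
\]
By \eqref{chi} and \eqref{dw}, $\Delta=d\lb^{-1/2}+O(\lb^{-3/2})$ for some $d$. The first row of $\tilde W_*e^{\Delta\sigma_3}W_*^{-1}$ is
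\[
\Big(\sqrt{\chi/\tilde\chi}\,\cosh\Delta-\frac{\beta\sinh\Delta}{\sqrt{\chi\tilde\chi}},\ \frac{\sinh\Delta}{\sqrt{\chi\tilde\chi}}\Big),
\]
evaluated at $(x,t)$. Here $\beta=O(1/\lb)$ and $\sqrt{\chi/\tilde\chi}=1+\frac{u(x,t,\e)-w_N}{4\lb}+O(\lb^{-2})$. Multiplication by $E^{-1}$ gives the result.
\end{proof}

\begin{proposition}\label{formula}
As $\e\to0$, uniformly in $x$,
\begin{equation}\label{uE}
u(x,t,\e)=w_N(x,t)+4E^{(1)}_{11}-2\big(E^{(1)}_{12}\big)^2+O(\e^{aN-C}).
\end{equation}
\end{proposition}

\begin{proof}
The radii $h(z)^2$ vary slowly. So there are a locally finite cover of $\mathbb C$ by disks $\mathcal D_{z_i}$, $z_i\notin\mathbb R$, and a subordinate smooth partition of unity $\{\rho_i\}$ with $\sum|\nabla\rho_i|=O(h^{-2})$. Put $R=\sum\rho_iR_{z_i}$. On $\mathcal D_{z_k}$ we have $R\approx R_{z_k}$ by \eqref{glue}, and $\bar\partial R=\sum_i(R_{z_i}-R_{z_k})\bar\partial\rho_i$. Hence
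\[
|\bar\partial R|\le C_N\,h^{aN-C}|R|\qquad\mbox{on }\mathbb C,
\]
with constants independent of $\e$. By Proposition \ref{infty}, $R$ is bounded and tends to $(1,0)$ at infinity. Therefore
\[
R(\lb)=(1,0)+\frac1\pi\int_{\mathbb C}\frac{\bar\partial R(z)}{\lb-z}\,d^2z .
\]
For large $N$ this gives $\sup|R|\le1+O(\e^{aN-C})\sup|R|$, so $\sup|R|\le2$ for small $\e$. Stokes' theorem on large disks now yields $R^{(1)}=\frac1\pi\int\bar\partial R\,d^2z=O(\e^{aN-C})$. Eliminating $d$ from the two components of $R^{(1)}$ gives \eqref{uE}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
At a Hopf point $E=I$. Since $N$ is arbitrary, \eqref{uE} proves (i). In (ii), if $x^--x>r^{1/2}$, then again $E=I$, and the terms $q_{n_j}(s_j)$ are exponentially small. We may thus assume that $|x-x^-|\le r^{1/2}$.

Consider one level $v=v_j$, and put $\ell=\sqrt{u-\lb}$. Near $v$ we have $\chi=i\ell+O(\e^2)$ and $\beta=O(\e)$ at $(x,t)$. Up to $O(\e)$, conjugation by $W_*$ therefore maps
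\[
\sigma_1\mapsto\sigma_3,\qquad\sigma_2\mapsto\mat0{1/\ell}\ell0,\qquad\sigma_3\mapsto\mat0{-i/\ell}{i\ell}0 .
\]
By \eqref{Phi1}, $V_j=I+\eta\Lambda_1+O(\eta^2)$ on the circle, where
\begin{equation}\label{L1}
\Lambda_1=\frac1{2\zeta(\lb)}\mat{-q\cos\Omega}{(q\sin\Omega+p)/\ell}{(q\sin\Omega-p)\,\ell}{q\cos\Omega}.
\end{equation}
Here $q,p$ stand for $q_{n_j},p_{n_j}$ evaluated at $\hat s(\lb)$. By small norm theory, $E^{(1)}$ is the sum of the terms $\eta\Res_v\Lambda_1$ over the levels, up to $O(\e^{2/(2n+1)})$. We have
\begin{equation}\label{replace}
\Omega=\Theta_j/\e+O(\e),\qquad \hat s(v)=s_j+O(\eta^2s_j^2+\e),\qquad u-u^-=O(\eta^2|s_j|).
\end{equation}
The powers of $s_j$ in these errors are absorbed by the exponential decay of the $\Phi_l$ and their derivatives. Inserting $2\zeta'(v)=c_j^{1/(2n_j+1)}$ and $w_N=u_H+O(\e^2)$ in \eqref{uE} proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
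As before we may assume that $|x-x^-|\le r^{1/2}$. There is one level, and $\eta=\e^{1/3}$. By \eqref{logPhi}, $\log V_1=\eta\Lambda_1+\eta^2\Lambda_2+O(\e)$ on the circle, with
\[
(\Lambda_2)_{11}=-\frac{(q'+pq)(\hat s(\lb))}{4\zeta(\lb)^2}\,\sin\Omega .
\]
Write $\Lambda_1=\mathsf A/(\lb-v)+\mathsf B+O(\lb-v)$. We expand $\log E=\log E_1+\log V_1+\frac12[\log E_1,\log V_1]+O(\e)$ in powers of $\eta$, and take principal parts at $v$. This gives
\[
E^{(1)}=\eta\mathsf A+\eta^2\big(\Res_v\Lambda_2+\tfrac12[\mathsf A,\mathsf B]\big)+O(\e).
\]
From \eqref{dphi}, \eqref{zeta}, and \eqref{shat} we find
\[
k:=\frac{\zeta''(v)}{\zeta'(v)}=\frac{c_2}6-\frac1{4D},\qquad
\hat s'(v)=s_*+O(\eta^2s^2+\e),\qquad s_*=s\Big(\frac1{4D}-\frac k2\Big).
\]
This error and those in \eqref{replace} contribute $O(\e)$ to $E^{(1)}$, and we drop them. Using \eqref{L1}, \eqref{PII}, and $p'=-q^2$, we obtain
\begin{align*}
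&c^{1/3}\mathsf A_{11}=-q\cos\Omega,\qquad c^{1/3}\mathsf A_{12}=(p+q\sin\Omega)/\sqrt D,\\
&c^{2/3}[\mathsf A,\mathsf B]_{11}=(p^2-q^2\sin^2\Omega)/D+2s_*(pq'+q^3)\sin\Omega,\\
&c^{2/3}\Res_v(\Lambda_2)_{11}=\big(k(q'+pq)-s_*(sq+q^3+pq')\big)\sin\Omega .
\end{align*}
Substitution in \eqref{uE} gives
\begin{multline*}
u(x,t,\e)=u_H-\frac{4\eta}{c^{1/3}}\,q\cos\Omega\\
+\frac{4\eta^2}{c^{2/3}}\Big[\Big(k(q'+pq)-\frac{pq}D-s_*sq\Big)\sin\Omega-\frac{q^2}D\sin^2\Omega\Big]+O(\e),
\end{multline*}
which is \eqref{main}.

For bounded $s$, substitute $x-x^-=-c^{1/3}\sqrt D\,s\eta^2$. Then $W_*$, $\hat s(\lb)$, $\Omega-\Theta/\e$, and $w_N-u_H$ have expansions in $\eta$ whose coefficients are polynomial in $s$ and analytic in $\lb$. The leading term of $\hat s(v)$ is $s$. So $V_1$ has an expansion in $\eta$ with meromorphic coefficients, whose Laurent coefficients at $v$ are polynomials in $s,q,q',e^{\pm i\Theta/\e}$. The terms of the Neumann series for $E^{(1)}$ are iterated residues of these functions. Since $N$ is arbitrary in \eqref{uE}, the last claim follows.
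\end{proof}

\section{Regularity of the leading edge}\label{sec5}

In this section we prove Theorem \ref{thm2}.

\subsection{Proof of (i)}

Write $J=1+6tu_0'(y)$ and $D=u_0(y)-\lb$. Let $\mathcal C$ be the set of $(\lb,y,t)$ with $D>0$, $J>0$, $T=t$, and $T_\lb=0$. Each level of a leading edge point gives a point of $\mathcal C$. By \eqref{dphi}, the two equations are equivalent to $\phi_\lb=\phi_{\lb\lb}=0$, and on $\mathcal C$
\[
d\phi_\lb=-\tfrac12JD^{-1/2}dy-6D^{1/2}dt,\qquad
d\phi_{\lb\lb}=6D^{1/2}T_{\lb\lb}\,d\lb-\tfrac14JD^{-3/2}dy+3D^{-1/2}dt .
\]
The minor with respect to $(y,t)$ is $-3J/D\neq0$. So $\mathcal C$ is a smooth curve, locally parametrized by $\lb$, along which
\begin{equation}\label{curve}
dt=-DT_{\lb\lb}\,d\lb,\qquad J\,dy=-12D\,dt .
\end{equation}
The set $\mathcal B_1\subset\mathcal C$ where $T_{\lb\lb}=0$ is thus the critical set of the function $t$ on $\mathcal C$. By Sard's theorem, the corresponding times have measure zero.

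Let $\mathcal B_2$ be the set of $(\lb,\lb',y,t)$ such that $\lb\ne\lb'$ and both $(\lb,y,t)$ and $(\lb',y,t)$ lie in $\mathcal C\setminus\mathcal B_1$. Near these two points $\mathcal C$ is a graph over $t$, and by \eqref{curve} the two slopes $dy/dt$ differ. Hence the points of $\mathcal B_2$ are isolated, and $\mathcal B_2$ is countable. Every leading edge point which is not regular gives a point of $\mathcal B_1$ or $\mathcal B_2$. This proves (i).

\subsection{Proof of (ii) and (iii)}

Comparison with a linear function in \eqref{T} shows that
\begin{equation}\label{compare}
T(\lb;y)>t\qquad\mbox{if $1+6tu_0'>0$ between $y$ and $y_\lb$.}
\end{equation}
We also have $y_\lb-y\le CT(\lb;y)\sqrt{u_0(y)-\lb}$ for $\lb<u_0(y)$. We claim that
\[
K_t=\{(\lb,y):\ \lb\le u_0(y),\ T(\lb;y)\le t\}
\]
is compact. It is bounded, because $\lb\ge\inf u_0$ and $y$ is within a bounded distance of the compact set $\{1+6tu_0'\le0\}$. At a limit point with $\lb<u_0(y)$, Fatou's lemma gives $T\le t$. At a limit point with $\lb=u_0(y)$, the intervals $[y,y_\lb]$ shrink to a point, and \eqref{compare} gives $1+6tu_0'(y)\le0$. So $K_t$ is closed.

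Let $t>t_c$ be such that $-1/(6t)$ is a regular value of $u_0'$. By Sard's theorem this excludes a set of measure zero. Let $y_c$ be the first zero of $1+6tu_0'$. This function is negative just to the right of $y_c$. By \eqref{Abel}, $T(\lb;y_c)<t$ for some $\lb<u_0(y_c)$, and by continuity the same holds slightly to the left of $y_c$. The smallest value $y^-$ of $y$ on $K_t$ therefore satisfies $y^-<y_c$.

For $y\le y^-$ and $\lb\ge u_0(y)$ we have $T(\lb;y)>t$, by \eqref{T} and \eqref{compare}. So every $y<y^-$ gives a Hopf point, and these points fill the half line $x<x^-=y^-+6tu_0(y^-)$. Since $T$ is continuous where it is finite and $\lb<u_0(y)$, the minimality of $y^-$ gives $\min_\lb T(\lb;y^-)=t$. Hence $x^-$ is a leading edge point, and (ii) follows from (i).

Now let $u_0$ be analytic, and fix $t_1$. The function $u_0'$ has finitely many critical values in $(-\infty,-1/(6t_1)]$. Near each point of $K_{t_1}$, the restriction of $T$ to $\lb\le u_0(y)$ extends analytically; at points with $\lb=u_0(y)$ this follows from \eqref{Abel}. So the parts of $\mathcal B_1$ and $\mathcal B_2$ with $t\le t_1$ are bounded semianalytic sets. They have finitely many connected components \cite{BM}. Each component projects to an interval of times of measure zero, that is, to a single time. This proves (iii).

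\subsection{Proof of (iv)}

We take $t=1/6$, $y^-=0$, and $u_0(0)=-1$. The integral in \eqref{Abel} multiplies $(\lb+1)^l$ by $\int_0^1(1-\sigma^2)^ld\sigma>0$. So there is a polynomial $f$ with $f(-1)=0$ for which the right side of \eqref{Abel} equals $1+a(\lb+2)^{2n}$. For small $a>0$ we have $f'<0$ on $[-4,-1]$, and $f'(-1)=-1-a$.

Choose a negative Schwartz function $u_0$ with a single hump and minimum value in $(-4,-3)$, such that the inverse $f_L$ of its decreasing part satisfies
\[
f_L=f\ \mbox{ on }[-3,-1],\qquad f_L'\le f'\ \mbox{ below }-3,\qquad f_L'<-1\ \mbox{ on }[-1,0).
\]
By \eqref{Abel} and \eqref{compare}, $T(\lb;0)\ge t$ for all $\lb$. Equality holds only at $\lb=-2$, which is a level of order $n$. Let $y<0$. For $\lb\ge-1$ we have $T(\lb;y)>t$ by \eqref{compare}. For $\lb<-1$ with $T$ finite, \eqref{dphi} gives $\phi_{\lb y}<0$ on $[y,0]$, so $\phi_\lb(\lb;y,t)>\phi_\lb(\lb;0,t)\ge0$. Thus all points to the left of $x^-$ are Hopf points, and Theorem \ref{thm2} is proved.

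\end{document}
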